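\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{The Invariant Measures of Zero Range Processes\\ with Inhomogeneous Jump Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider zero range processes with a doubly stochastic jump kernel on an infinite set of sites. The jump rates are bounded and nondecreasing in the occupation number, and they may depend on the site in any way. This class contains the inhomogeneous $q$-TAZRP and its analogues on $\Z^d$. We prove that every invariant measure is a mixture of product measures. We assume no translation invariance, recurrence or moment condition, and the result is new even for homogeneous rates. For ergodic random rates on $\Z^d$ we then prove convergence to equilibrium from every ergodic initial state of finite density. Above the critical density the limit is the maximal invariant measure, in every dimension and for every kernel.
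\end{abstract}

\section{Introduction}

In the zero range process (ZRP) of Spitzer \cite{Spitzer}, a particle leaves a site at a rate determined by the occupation of that site. The process has explicit product invariant measures, and it keeps them when the rates vary from site to site. The first question of its ergodic theory is whether there are any others.

One member of the family, the $q$-TAZRP of Sasamoto and Wadati \cite{SW}, is solvable by the Bethe ansatz. Wang and Waugh \cite{WW}, extending Korhonen and Lee \cite{KL}, computed its transition probability for arbitrary site dependent rates, and asymptotics were derived in \cite{LW}. These formulas describe $n$ particles that jump to the right on $\Z$. At positive density, inhomogeneous rates have a further effect. The slowest sites limit the flux, so the product measures may exist only up to a finite critical density \cite{BFL,Evans,KF}. To know the long time behaviour of the system, one must find all its invariant measures and decide which one is reached from a given initial state.

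For homogeneous nondecreasing rates, Andjel \cite{Andjel} found all the invariant measures in two cases: recurrent kernels, and nearest neighbour jumps on $\Z$ with bounded rates. He also found the translation invariant ones on $\Z^d$. Sethuraman \cite{Sethuraman} proved that the product measures are extremal, and Liggett \cite{Liggett78} treated independent particles. As far as we know, the classification has remained open for general transient kernels, for example for the simple random walk on $\Z^3$ and for a walk with drift on $\Z^2$. See \cite{BL} for the corresponding problem for the exclusion process.

For inhomogeneous rates, Andjel, Ferrari, Guiol and Landim \cite{AFGL} treated totally asymmetric jumps on $\Z$ with rates that do not depend on the number of particles present. They classified the invariant measures and proved that supercritical initial states converge to the maximal one. Bahadoran, Mountford, Ravishankar and Saada \cite{BMRS1,BMRS2} proved convergence for bounded nondecreasing rates and asymmetric nearest neighbour jumps on $\Z$. On $\Z^d$, Ferrari and Sisko \cite{FS} showed that every limit is dominated by the maximal invariant measure. This gives convergence when the initial law dominates that measure, and leaves open the case where only its density is larger.

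In this paper we settle the classification for all bounded nondecreasing rates and all doubly stochastic kernels without a finite closed class. We settle the convergence problem for all ergodic rates and initial states on $\Z^d$. The usual coupling argument shows that two coupled systems become ordered, but it needs translation invariance, recurrence or one-dimensional geometry. We use instead the time reversal symmetry that underlies the prefactor in the formula of \cite{WW}. It expresses the effect of adding one particle at time $t$ through a second class particle that runs backward in time. Two such particles can be made to follow the same path in space, and then they coalesce whatever the dimension is.

Several ingredients have classical origins. The coalescence is a version of the zero--two law \cite{OS}, and is close in spirit to the coupling of tandem queues in \cite{MP}. The equation that it yields is partial balance \cite{Kelly}, and we pass from this to product measures as in the characterization of Poisson processes by their conditional intensity \cite{NZ}. In the proof of convergence we use Liggett's ordering argument \cite{Liggett76}, a forced jump comparison modelled on the abelian property of activated random walks \cite{RS}, and a form of Tartar's commutation relation \cite{Tartar}.

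\subsection{Description of the model}

Let $S$ be a countable set and $\N=\{0,1,2,\dots\}$. The kernel $p(x,y)\ge0$ on $S$ satisfies
\begin{equation}\label{eq:p}
p(x,x)=0,\qquad \sum_y p(x,y)=\sum_y p(y,x)=1,\qquad \lim_{n\to\infty}p^n(x,y)=0\qquad (x,y\in S).
\end{equation}
The last condition only excludes finite closed classes. It holds for every translation invariant kernel on $\Z^d$ with $p(x,x)=0$, and for every irreducible doubly stochastic kernel on an infinite set. Each site $x$ has a rate function $g_x$ with
\begin{equation}\label{eq:g}
0=g_x(0)<g_x(1)\le g_x(2)\le\dots\le1,\qquad g_x(\infty):=\lim_{k\to\infty}g_x(k).
\end{equation}
Any other uniform upper bound can be reduced to $1$ by a change of time. In a configuration $\eta\in\N^S$, a particle jumps from $x$ to $y$ at rate $g_x(\eta(x))p(x,y)$. We write $\delta_x$ for the configuration with a single particle at $x$. The $q$-TAZRP of \cite{WW}, with bounded conductances $a_x$, is the case $S=\Z$, $p(x,x+1)=1$, $g_x(k)=a_x(1-q^k)$.

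We use the graphical construction. Each site $x$ carries an independent rate one Poisson process of \emph{marks}. A mark has a uniform variable $U\in[0,1]$ and a destination $y$ with law $p(x,\cdot)$, and it moves a particle from $x$ to $y$ if $U\le g_x(\eta(x))$. Marks directed into a given site have total rate one. Tracing them backward shows that $\eta_t(x)$ depends on finitely many marks and finitely many initial values. So the construction defines a Feller process on the compact space $(\N\cup\{\infty\})^S$, and finite occupation numbers stay finite. Different initial configurations are always run with the same marks, and then $\zeta_0\le\eta_0$ implies $\zeta_t\le\eta_t$. By an \emph{invariant measure} we mean an invariant probability measure on $\N^S$.

Put $g_x(k)!=g_x(1)\cdots g_x(k)$, and let
\[
\mathcal H=\Big\{u\colon S\to[0,1]\ \Big|\ u(x)=\sum_y u(y)p(y,x)\ \text{ and }\ u(x)<g_x(\infty)\ \text{ for all }x\Big\}.
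\]
For $u\in\mathcal H$, let $\nu_u$ be the product measure with marginals
\begin{equation}\label{eq:nu}
\nu_u(\eta(x)=k)\ \propto\ \frac{u(x)^k}{g_x(k)!},\qquad k\in\N .
\end{equation}
It is classical that $\nu_u$ is invariant \cite{Spitzer,Andjel,AFGL}. Under $\nu_u$, the mean of $g_x(\eta(x))$ is $u(x)$.

\subsection{Main results}

\begin{Theorem}\label{thm:main}
Assume \eqref{eq:p} and \eqref{eq:g}. Every invariant measure has the form
\[
\mu=\int_{\mathcal H}\nu_u\,Q(du)
\]
for a unique probability measure $Q$ on $\mathcal H$. In particular, the extremal invariant measures are exactly the $\nu_u$ with $u\in\mathcal H$.
\end{Theorem}

Suppose that $S=\Z^d$ and $p(x,y)=p(y-x)$, and that the support of $p$ generates $\Z^d$ as a group. The Choquet--Deny theorem \cite{CD} says that the bounded harmonic functions of such a kernel are constant. Writing $\nu_\lambda$ for $\nu_u$ with $u\equiv\lambda$, we get the following.

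\begin{Corollary}\label{cor:Zd}
For such a kernel on $\Z^d$, $d\ge1$, and any rates satisfying \eqref{eq:g}, the invariant measures are exactly the mixtures of the $\nu_\lambda$ with $0\le\lambda<g_x(\infty)$ for all $x$.
\end{Corollary}

For the second theorem we keep this kernel and take $g_x(k)=a_xg(k)$. Here $g$ satisfies \eqref{eq:g} with $g(\infty)=1$, and $a=(a_x)$ is a stationary random field with values in $[c,1]$, where $c>0$ is the essential infimum of $a_0$. We write $\nu^a_\lambda$ to show the dependence on $a$. For $0\le z<1$ let $R(z)$ be the mean of the law proportional to $z^k/g(k)!$, and put $R(1)=R(1-)=\infty$. Define
\[
\bar R(\lambda)=\E R(\lambda/a_0)\quad(0\le\lambda\le c),\qquad \rho_c=\bar R(c)\in(0,\infty],\qquad \Phi(\rho)=\bar R^{-1}(\rho\wedge\rho_c).
\]
Thus $\bar R(\lambda)$ is the density of $\nu_\lambda^a$, and $\rho_c$ is the critical density. The function $\Phi$ is continuous, and it equals $c$ for $\rho\ge\rho_c$.

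\begin{Theorem}\label{thm:conv}
Let $(a,\eta_0)$ be jointly stationary and ergodic under the shifts of $\Z^d$, with $\rho=\E\eta_0(0)<\infty$. Given $(a,\eta_0)$, let $\xi_0$ have law $\nu^a_{\Phi(\rho)}$. Then
\[
\lim_{t\to\infty}\P\big(\eta_t(0)\ne\xi_t(0)\big)=0 .
\]
Consequently, for every bounded local function $F$,
\[
\E\big[F(\eta_t)\mid a,\eta_0\big]\longrightarrow\int F\,d\nu^a_{\Phi(\rho)}\qquad\text{in probability}.
\]
\end{Theorem}

\begin{Remark}
If $\rho>\rho_c$, the density is $\rho$ at all times, while the limit $\nu_c^a$ has density $\rho_c$. So exactly the excess $\rho-\rho_c$ escapes. The theorem applies, for instance, to i.i.d.\ rates with a constant or an independent i.i.d.\ initial configuration. The convergence is in probability over $(a,\eta_0)$; we do not prove the almost sure convergence that \cite{AFGL,BMRS1,BMRS2} obtain on $\Z$. Neither theorem covers unbounded or non-monotone rates.
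\end{Remark}

\subsection*{Organization of the paper}

Section~\ref{sec:one} concerns one particle that moves along a given path with arbitrary time dependent rates. In Section~\ref{sec:n} we reduce the effect of adding a particle to a finite system to this one particle problem. The infinite system is treated in Section~\ref{sec:inf}, where Theorem~\ref{thm:main} is proved. Section~\ref{sec:conv} contains the proof of Theorem~\ref{thm:conv}.

\section{One particle case}\label{sec:one}

Let $\Pi_0,\Pi_1,\dots$ be independent Poisson processes on $(0,\infty)$ whose intensities are arbitrary measurable functions bounded by $1$. Consider a particle with states $0,1,2,\dots$ that runs backward in time, and passes from state $j$ to state $j+1$ when it meets a point of $\Pi_j$. Put
\begin{equation}\label{eq:J}
J_j(t)=\max\big(\Pi_j\cap(0,t)\big),\qquad \varphi_n=J_n\circ\dots\circ J_1,
\end{equation}
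with $\max\varnothing=0$. These functions are nondecreasing. A particle in state $1$ at time $t$ enters state $n+1$ at time $\varphi_n(t)$, provided this time is positive. The next lemma says that for most $t$ it forgets a bounded change in its starting time.

\begin{Lemma}\label{lem:one}
There is a sequence $d_n\to0$, which does not depend on the intensities, such that for all $0<L<T$,
\[
\int_L^T\P\big(\varphi_n(t-L)\ne\varphi_n(t)\big)\,dt\le LTd_n .
\]
\end{Lemma}

\begin{proof}
Let $M_n$ be the number of positive values of $\varphi_n$ on $[0,T]$. Then $\varphi_n$ has at most $M_n$ jumps there, so the integral is at most $L\,\E M_n$. Also $\E M_1\le T$.

Condition on $\Pi_1,\dots,\Pi_n$. Let $s_1<\dots<s_M$ be the positive values of $\varphi_n$, and let $s_0=0$. Then $M_{n+1}$ is the number of intervals $[s_{i-1},s_i)$ that meet $\Pi_{n+1}$. By concavity, its conditional mean is at most
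\[
\sum_{i=1}^M\big(1-e^{-(s_i-s_{i-1})}\big)\le T\psi(M/T),\qquad\text{where }\ \psi(d)=d\big(1-e^{-1/d}\big),\quad\psi(0)=0.
\]
The function $\psi$ is increasing and concave. Jensen's inequality gives $\E M_n\le Td_n$, where $d_1=1$ and $d_{n+1}=\psi(d_n)$. Since $\psi(d)<d$ for $d>0$, we have $d_n\to0$.
\end{proof}

\section{$n$ particle case}\label{sec:n}

For a finite measure $\mu$ on $\N^S$ and a site $x$, define the measure $A_x\mu$ by
\begin{equation}\label{eq:A}
\int F\,dA_x\mu=\int g_x(\eta(x))\,F(\eta-\delta_x)\,\mu(d\eta).
\end{equation}
It describes the other particles at a moment when one particle leaves $x$. By \eqref{eq:nu} we have $A_x\nu_u=u(x)\nu_u$. Hence every mixture of the $\nu_u$ satisfies the \emph{partial balance} equations
\begin{equation}\label{eq:pb}
A_x\mu=\sum_y p(y,x)\,A_y\mu,\qquad x\in S.
\end{equation}
In this section we bound the error in \eqref{eq:pb} for a system with finitely many particles. Such a system is a Markov chain on a countable set.

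We first recall how an extra particle is added. Let
\[
b_x(k)=g_x(k+1)-g_x(k)\in[0,1].
\]
Given the trajectory of a ZRP $\zeta_t$, let a \emph{second class particle} $X_t$ jump from $x$ to $y$ at rate $b_x(\zeta_t(x))p(x,y)$. Then $\zeta_t+\delta_{X_t}$ is again a ZRP, because its rate of jumps out of $x$ is $g_x$ evaluated at its own occupation number. The sequence of sites visited by $X_t$ is a $p$-chain, which can be sampled in advance, independently of $\zeta$. Only the holding times depend on $\zeta$.

We use this construction backward in time. Fix $x\in S$ and a trajectory $(\zeta_s)_{s\ge0}$. Let $x_0=x,x_1,x_2,\dots$ be an independent Markov chain with kernel $\hat p(y,z)=p(z,y)$. Given all of these, let $\Pi_0,\Pi_1,\dots$ be independent Poisson processes, where $\Pi_j$ has intensity $b_{x_j}(\zeta_s(x_j))\,ds$. Run two particles of Section~\ref{sec:one} from time $t$ down to time $0$, one from state $0$ and one from state $1$. If their final states are $i$ and $i'$, set
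\[
Y(t)=x_i,\qquad Y'(t)=x_{i'}.
\]
Particles that meet stay together. So, in the notation \eqref{eq:J},
\begin{equation}\label{eq:meet}
\varphi_n(J_0(t))=\varphi_n(t)>0\quad\text{implies}\quad Y(t)=Y'(t).
\end{equation}

\begin{Lemma}\label{lem:n}
Let $\zeta_0$ have almost surely finitely many particles, and let $\mu_t$ be the law of $\zeta_t$. Suppose that $A_y\mu_0\le K\mu_0$ for all $y\in S$. Then $A_x\mu_t\le K\mu_t$ for all $x$ and $t$. Moreover, if $|F|\le1$, then
\begin{equation}\label{eq:error}
\Big|\int F\,dA_x\mu_t-\sum_yp(y,x)\int F\,dA_y\mu_t\Big|\le K\,\P\big(Y(t)\ne Y'(t)\big).
\end{equation}
\end{Lemma}

\begin{proof}
For a finite configuration put $m(\eta)=\prod_y1/g_y(\eta(y))!$. Let $\hat\zeta$ be the ZRP with the same rates and with kernel $\hat p$. If $\eta'=\eta-\delta_y+\delta_z$, then
\[
m(\eta)\,g_y(\eta(y))\,p(y,z)=m(\eta-\delta_y)\,p(y,z)=m(\eta')\,g_z(\eta'(z))\,\hat p(z,y).
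\]
Both $p$ and $\hat p$ are stochastic, so both chains leave $\eta$ at total rate $\sum_yg_y(\eta(y))$. Comparing the densities of paths, and writing $f_t=\mu_t/m$, we obtain
\begin{equation}\label{eq:rev}
\E\big[G\big((\zeta_{t-s})_{0\le s\le t}\big);\ \zeta_t=\eta\big]=m(\eta)\,\hat\E_\eta\big[G\big((\hat\zeta_s)_{0\le s\le t}\big)f_0(\hat\zeta_t)\big]
\end{equation}
for every nonnegative function $G$ of the path. In particular $f_t(\eta)=\hat\E_\eta f_0(\hat\zeta_t)$.

By \eqref{eq:A},
\[
A_y\mu_t(\eta)=g_y(\eta(y)+1)\,\mu_t(\eta+\delta_y)=m(\eta)f_t(\eta+\delta_y).
\]
So the hypothesis says that $f_0(\eta+\delta_y)=r(\eta,y)f_0(\eta)$ for some function $r$ with values in $[0,K]$. Realize the $\hat p$-process started from $\eta+\delta_x$ as $\hat\zeta_s+\delta_{\hat X_s}$, where $\hat\zeta_0=\eta$ and $\hat X$ is a second class particle started at $x$. Then
\[
A_x\mu_t(\eta)=m(\eta)\,\hat\E_\eta\big[r(\hat\zeta_t,\hat X_t)\,f_0(\hat\zeta_t)\big].
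\]
Average over $\hat X$ given $\hat\zeta$, and apply \eqref{eq:rev}. The particle $\hat X$ becomes the backward particle started from state $0$, and we find
\begin{equation}\label{eq:key}
A_x\mu_t(\eta)=\E\big[r(\zeta_0,Y(t));\ \zeta_t=\eta\big].
\end{equation}
This proves $A_x\mu_t\le K\mu_t$. The backward particle started from state $1$ begins at the site $x_1$, which equals $y$ with probability $p(y,x)$. So \eqref{eq:key}, applied at each site $y$, gives
\[
\sum_yp(y,x)A_y\mu_t(\eta)=\E\big[r(\zeta_0,Y'(t));\ \zeta_t=\eta\big].
\]
Subtracting the two identities yields \eqref{eq:error}.
\end{proof}

\begin{Remark}
For the $q$-TAZRP, $m$ is, up to a sign, the factor that multiplies the contour integrals in \cite[Theorem~1.1]{WW}. That theorem is thus an exact formula for $f_t$ when $\zeta_0$ is deterministic. Identity \eqref{eq:key} gives less information about $f_t$, but it needs no integrability and its consequence \eqref{eq:error} is uniform in the number of particles.
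\end{Remark}

\section{Infinite particle case}\label{sec:inf}

An arbitrary invariant measure need not satisfy the hypothesis of Lemma~\ref{lem:n}. We shall enforce it by deleting a small fraction of the particles. First we need two lemmas.

\begin{Lemma}\label{lem:empty}
\textup{(a)} For any two processes run with the same marks, any site $x$ and any $M\in\N$,
\[
\E\big(g_x(\eta_{t+1}(x))-g_x(\zeta_{t+1}(x))\big)^+\ge\frac{e^{-2}g_x(1)^{M+1}}{M!}\,\P\big(\zeta_t(x)<\eta_t(x),\ \zeta_t(x)\le M\big).
\]
\textup{(b)} Let $(\eta_t)_{t\in\R}$ be a stationary ZRP on $\N^S$. Almost surely, the set $\{t<0\mid\eta_t(x)=0\}$ has infinite Lebesgue measure for every $x$.
\end{Lemma}

\begin{proof}
(a) Suppose that $\zeta_t(x)=k\le M$ and $\eta_t(x)>k$. Consider the event that during $[t,t+1]$ no mark is directed into $x$, and that there are exactly $k$ marks at $x$, all with $U\le g_x(1)$. It has probability $e^{-2}g_x(1)^k/k!$, and on it $\zeta_{t+1}(x)=0<\eta_{t+1}(x)$.

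(b) Let $E_i$ be the event that $x$ is empty throughout $[i+\frac12,i+1]$. It occurs if $\eta_i(x)\le M$, no mark is directed into $x$ during $[i,i+1]$, and at least $M$ marks at $x$ during $[i,i+\frac12]$ have $U\le g_x(1)$. By Poincar\'e recurrence, almost surely there is an $M$ with $\eta_i(x)\le M$ for infinitely many integers $i>0$. By the conditional Borel--Cantelli lemma, $E_i$ occurs for infinitely many $i>0$. The sequence $(E_i)$ is stationary, so it also occurs for infinitely many $i<0$.
\end{proof}

\begin{Lemma}\label{lem:product}
Let $\mu$ be a probability measure on $\N^S$ that satisfies \eqref{eq:pb}, and suppose that $A_x\mu\le K\mu$ for all $x$. Then $\mu$ is a mixture of the $\nu_u$, $u\in\mathcal H$.
\end{Lemma}

\begin{proof}
Let $r_x=dA_x\mu/d\mu\in[0,K]$. Iterating \eqref{eq:pb} gives $r_x=\sum_yp^n(y,x)r_y$ almost surely. If a bounded function $F$ does not depend on $\eta(y)$, then $\int Fr_y\,d\mu=\int Fg_y(\eta(y))\,d\mu$ by \eqref{eq:A}. Since $p^n(y,x)\to0$ for each $y$, it follows that
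\[
\int Fr_x\,d\mu=\lim_{n\to\infty}\int F\sum_{y\notin\Lambda}p^n(y,x)\,g_y(\eta(y))\,d\mu
\]
for every bounded local $F$ and every finite set $\Lambda$. Thus $r_x$ is a weak limit in $L^2(\mu)$ of functions of $(\eta(y))_{y\notin\Lambda}$. A closed subspace is weakly closed, so $r_x$ is itself almost surely such a function. As $\Lambda$ is arbitrary, $r_x$ has a version that is measurable for the tail $\sigma$-field $\mathcal T$.

A tail measurable function does not change when a particle is removed. Hence almost every conditional law $\mu'$ of $\mu$ given $\mathcal T$ satisfies $A_x\mu'=u(x)\mu'$ for all $x$, where the constants $u(x)$ are the values of the $r_x$. For the marginal of $\mu'$ on a finite set containing $x$, this reads
\[
g_x(\eta(x)+1)\,\mu'(\eta+\delta_x)=u(x)\,\mu'(\eta).
\]
So $\mu'$ is the product measure \eqref{eq:nu}. Since $g_x(k)!\le g_x(\infty)^k$, it can be normalized only if $u(x)<g_x(\infty)$. Finally $u(x)=\sum_yu(y)p(y,x)$ by \eqref{eq:pb}.
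\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu$ be invariant, and let $(\eta_t)_{t\in\R}$ be the stationary process with marginal $\mu$.

\medskip\noindent\emph{Deleting particles.}
Fix $\eps\in(0,1)$. Let $(G_x)$ be independent of each other and of the process, with $\P(G_x\ge i)=\eps^i$ for $i\in\N$. Put
\[
\zeta_0(x)=(\eta_0(x)-G_x)^+ .
\]
For a finite set $\Lambda$, let $\zeta_0^\Lambda$ equal $\zeta_0$ on $\Lambda$ and $0$ elsewhere. Then $\zeta_t^\Lambda\le\zeta_t\le\eta_t$ for $t\ge0$. For all $n,k\in\N$ we have
\[
\P\big((n-G_x)^+=k+1\big)\le\eps^{-1}\,\P\big((n-G_x)^+=k\big).
\]
Conditioning on $\eta_0$ and using $g_x\le1$, we see that the law of $\zeta_0^\Lambda$ satisfies the hypothesis of Lemma~\ref{lem:n} with $K=\eps^{-1}$.

Let $\bar\mu_T$ be the average over $t\in[0,T]$ of the law of $\zeta_t$. These measures are dominated by $\mu$, so they are tight on $\N^S$. Let $\mu^\eps$ be a limit point as $T\to\infty$.

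\medskip\noindent\emph{Partial balance for $\mu^\eps$.}
Fix $x$, and construct $(x_j)$, $(\Pi_j)$, $Y$ and $Y'$ from $\zeta^\Lambda$ as in Section~\ref{sec:n}. When $\eta_s(x_j)=0$, we also have $\zeta^\Lambda_s(x_j)=0$, and the intensity of $\Pi_j$ is $g_{x_j}(1)$. We may therefore arrange that $\Pi_j\supset\Pi_j'\cap(0,\infty)$, where the $\Pi_j'$ are conditionally independent Poisson processes on $\R$ with intensities $g_{x_j}(1)\one\{\eta_s(x_j)=0\}\,ds$.

The family $(\Pi'_j)$ is stationary in time, and its law does not depend on $\Lambda$. By Lemma~\ref{lem:empty}(b), each $\Pi'_j$ is unbounded below. Let $J'_j(t)=\max(\Pi_j'\cap(-\infty,t))$. Then $J_j(t)\ge J_j'(t)$ for $t\ge0$, and
\[
t-J_n'\circ\dots\circ J_0'(t)
\]
has the law of a finite random variable $\sigma_n$ that depends on neither $t$ nor $\Lambda$.

Let $t>L$. By \eqref{eq:meet} and the monotonicity of $\varphi_n$, the event $Y(t)\ne Y'(t)$ implies one of
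\[
J_0(t)<t-L,\qquad \varphi_n(t-L)\ne\varphi_n(t),\qquad \varphi_n(J_0(t))=0 .
\]
The first has probability at most $\P(\sigma_0>L)$, and the third at most $\P(\sigma_n\ge t)$. For the second we apply Lemma~\ref{lem:one} conditionally on the trajectories and on $(x_j)$. This gives
\begin{equation}\label{eq:avg}
\frac1T\int_0^T\P\big(Y(t)\ne Y'(t)\big)\,dt\le\frac LT+\P(\sigma_0>L)+Ld_n+\frac1T\int_0^T\P(\sigma_n\ge t)\,dt,
\end{equation}
uniformly in $\Lambda$.

Average \eqref{eq:error} over $t\in[0,T]$, for a local function $F$. Let first $\Lambda\uparrow S$, and then $T\to\infty$ along the chosen sequence. The integrand in \eqref{eq:A} is bounded and local, and $\sum_yp(y,x)=1$, so the left side passes to the limit. Then let $n\to\infty$, and finally $L\to\infty$. The bound \eqref{eq:avg} tends to $0$, so $\mu^\eps$ satisfies \eqref{eq:pb}. The inequality $A_x\mu^\eps\le\eps^{-1}\mu^\eps$ passes to the limit in the same way. By Lemma~\ref{lem:product},
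\[
\mu^\eps=\int_{\mathcal H}\nu_u\,Q_\eps(du)
\]
for some probability measure $Q_\eps$.

\medskip\noindent\emph{Convergence of $\mu^\eps$ to $\mu$.}
Let $\eps'=\E G_x=\eps/(1-\eps)$, and let
\[
n_x(t)=\int_0^t\E\big[g_x(\eta_s(x))-g_x(\zeta_s(x))\big]\,ds\in[0,t].
\]
This is the expected number of jumps out of $x$ that are made in $\eta$ but not in $\zeta$. The increments of $g_x$ are at most $1$, so
\[
n_x'(t)\le\E\big[\eta_t(x)-\zeta_t(x)\big]\le\eps'+\sum_yp(y,x)\,n_y(t)-n_x(t).
\]
Hence $\bar n=\sup_xn_x$ satisfies $\bar n(t)\le\int_0^te^{-(t-s)}(\eps'+\bar n(s))\,ds$. The function $\eps't$ satisfies this with equality, so $\bar n(t)\le\eps't$ by Gronwall's inequality. Now Lemma~\ref{lem:empty}(a) gives, for every $M$,
\[
\limsup_{T\to\infty}\frac1T\int_0^T\P\big(\zeta_t(x)\ne\eta_t(x)\big)\,dt\le\mu(\eta(x)>M)+\frac{e^2M!}{g_x(1)^{M+1}}\,\eps' .
\]
Since $\eta_t$ has law $\mu$, we conclude that $\mu^\eps\to\mu$ weakly as $\eps\to0$.

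Let $\bar{\mathcal H}$ be defined like $\mathcal H$, but with $u(x)\le g_x(\infty)$. It is compact in the product topology. If $u(x)=g_x(\infty)$, let the marginal of $\nu_u$ at $x$ be the point mass at $\infty$. Then $u\mapsto\nu_u$ is a continuous map from $\bar{\mathcal H}$ to the probability measures on $(\N\cup\{\infty\})^S$. For a limit point $Q$ of the $Q_\eps$ we therefore have $\mu=\int\nu_u\,Q(du)$. Since $\mu$ is carried by $\N^S$, we have $Q(\mathcal H)=1$.

\medskip\noindent\emph{Uniqueness.}
Fix $x$, and put $w_n(y)=n^{-1}\sum_{k<n}p^k(y,x)$. Then $\sum_yw_n(y)=1$, and $w_n(y)\le w_n(x)\to0$ by the strong Markov property. Under $\nu_u$, the sum $\sum_yw_n(y)g_y(\eta(y))$ has mean $u(x)$ and variance at most $w_n(x)$. So under $\mu$ these sums converge in probability for every $x$, and $Q$ is the joint law of their limits. Thus $\mu$ determines $Q$, and the statement about extremal measures follows.
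\end{proof}

\section{Proof of Theorem \ref{thm:conv}}\label{sec:conv}

All random fields in this section are jointly stationary with $a$. Adjoining independent i.i.d.\ variables at the sites, such as the marks, preserves ergodicity. Define the mean flux
\[
j(\eta)=\E\big[a_0g(\eta(0))\big],\qquad\text{so that}\qquad j(\xi)-j(\eta)\le\E\big(\xi(0)-\eta(0)\big)^+ .
\]
For $\kappa\in[0,c]$ with $\bar R(\kappa)<\infty$, let $\xi^\kappa_t$ be the process whose initial law given $(a,\eta_0)$ is $\nu^a_\kappa$. Then $(a,\eta_0,\xi_0^\kappa)$ is ergodic, and $\xi_t^\kappa$ has density $\bar R(\kappa)$ and flux $\kappa$.

Let $\eta$ and $\xi$ be any two processes of finite density. By shift invariance, the mean inflow at the origin equals the mean outflow. So the densities are constant in time, and $\Delta(t)=\E(\xi_t(0)-\eta_t(0))^+$ satisfies
\begin{equation}\label{eq:Delta}
\Delta'(t)=-\E\,\alpha(a,\eta_t,\xi_t)\le0,
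\end{equation}
where
\begin{align*}
\alpha(a,\eta,\xi)=\sum_yp(y,0)\Big[&\big(g_y(\xi(y))-g_y(\eta(y))\big)^+\one\{\eta(0)>\xi(0)\}\\
&+\big(g_y(\eta(y))-g_y(\xi(y))\big)^+\one\{\xi(0)>\eta(0)\}\Big].
\end{align*}
This is the rate at which discrepancies of opposite signs cancel at the origin.

The first lemma says that a larger density produces at least as large a flux, even when the configurations are not ordered.

\begin{Lemma}\label{lem:compare}
If $(a,\xi_0,\eta_0)$ is ergodic and $\E\xi_0(0)<\E\eta_0(0)<\infty$, then
\[
\limsup_{T\to\infty}\frac1T\int_0^T\big(j(\xi_t)-j(\eta_t)\big)\,dt\le0 .
\]
\end{Lemma}

\begin{proof}
For fixed $a$, let $V(\omega)$ be the expected number of jumps out of the origin during $[0,T]$, starting from the configuration $\omega$. It is bounded and continuous in $\omega$. We claim that if $\omega(x)\ge1$, then
\begin{equation}\label{eq:force}
V(\omega)\le\one\{x=0\}+\sum_yp(x,y)\,V(\omega-\delta_x+\delta_y).
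\end{equation}
By continuity we may take $\omega$ finite. Run the process from $\omega-\delta_x$, and sample a $p$-chain $x_0=x,x_1,\dots$. Let two second class particles follow this chain forward in time, one from $x_0$ and one from $x_1$, using the same Poisson process for the step from $x_i$ to $x_{i+1}$. The first never overtakes the second. So every step made by the first, except the step from $x_0$ to $x_1$, is also made by the second. This proves \eqref{eq:force}.

We now move $\xi_0$ towards $\eta_0$ in rounds. Put $\omega_0=\xi_0$ and $e_k=(\omega_k-\eta_0)^+$. To obtain $\omega_{k+1}$ from $\omega_k$, let $e_k(x)$ particles at every site $x$ make one independent $p$-step. Apply \eqref{eq:force} to each of these steps in a finite box, and let the box grow. This gives $\E V(\omega_k)\le\E e_k(0)+\E V(\omega_{k+1})$. Moreover $\E\omega_k(0)=\E\xi_0(0)$, and \eqref{eq:Delta} gives $\E V(\omega_k)\le\E V(\eta_0)+T\,\E e_k(0)$. Therefore
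\[
\int_0^T\big(j(\xi_t)-j(\eta_t)\big)\,dt=\E V(\xi_0)-\E V(\eta_0)\le k\,\E\xi_0(0)+T\,\E e_k(0).
\]
It remains to prove that $\inf_k\E e_k(0)=0$.

Suppose not. The excess $e_{k+1}(x)$ is at most the number of particles that arrive at $x$ in that round. Hence we can couple so that $e_k\le Z_k$, where $Z_k$ is obtained from $\xi_0$ by letting every particle make $k$ independent steps. The variables $Z_k(0)$ are uniformly integrable. Indeed, the particles of $\xi_0\wedge M$ contribute a term with second moment at most $M+M^2$, and the others contribute a term with mean $\E(\xi_0(0)-M)^+$. It follows that $\inf_k\P(e_k(0)\ge1)>0$. So the events
\[
E_x=\{e_k(x)\ge1\text{ for infinitely many }k\}
\]
have positive probability.

If $p(x,y)>0$, then on $E_x$ infinitely many particles almost surely arrive at $y$, and so $E_y$ occurs. Since $\P(E_x)=\P(E_y)$, the two events coincide almost surely. The support of $p$ generates $\Z^d$, so $E_0$ is shift invariant, and it has probability one by ergodicity. Once $e_k(0)\ge1$, we have $\omega_l(0)\ge\eta_0(0)$ for all $l\ge k$. Fatou's lemma now gives $\E\eta_0(0)\le\E\xi_0(0)$, a contradiction.
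\end{proof}

The next lemma uses the idea of Ferrari and Sisko \cite{FS} of placing infinitely many particles at the slow sites.

\begin{Lemma}\label{lem:upper}
Under the assumptions of Theorem~\ref{thm:conv}, $\limsup_{t\to\infty}j(\eta_t)\le c$.
\end{Lemma}

\begin{proof}
Fix $\gamma>0$ and let $B=\{x\mid a_x\le c+\gamma\}$, which is almost surely nonempty. Let $h(x)$ be the probability, given $a$, that the $p$-chain from $x$ never visits $B$. Then $h(x)\le\sum_yp(x,y)h(y)$, and the two sides have the same mean. So $h$ is harmonic, hence constant, hence zero. Thus the $p$-chain visits $B$ almost surely, and so does the $\hat p$-chain by the same argument.

Let $\zeta_0$ and $\bar\eta_0$ be infinite on $B$, and let $\zeta_0=0$ and $\bar\eta_0=\eta_0$ off $B$. Then $\zeta_t\le\bar\eta_t$ and $\eta_t\le\bar\eta_t$. Let $n_x(t)$ be the expected number of jumps of $\zeta$ out of $x$ up to time $t$, given $a$. We have $n_x(t)\le t$ everywhere, $n_x(t)\le(c+\gamma)t$ on $B$, and $n_x(t)\le\sum_yp(y,x)n_y(t)$ off $B$. Stopping the $\hat p$-chain at $B$ gives $n_x(t)\le(c+\gamma)t$ for all $x$. The process $\zeta_t$ is stochastically increasing in $t$, because $\zeta_0$ is the least configuration that is infinite on $B$. So $n_x'$ is nondecreasing, and we get $j(\zeta_t)\le c+\gamma$ for all $t$.

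Now put
\[
\phi_x(t)=\E\big[g_x(\bar\eta_t(x))-g_x(\zeta_t(x))\mid a,\eta_0\big],\qquad N_x=\int_0^T\phi_x(t)\,dt .
\]
Then $0\le N_x\le T$, with $N_x=0$ on $B$, and $N_x\le\eta_0(x)+\sum_yp(y,x)N_y$ off $B$. Let $v_k(x)$ be the probability, given $a$, that the $p$-chain from $x$ first visits $B$ at step $k$. For $k\ge1$, multiply the last inequality at $x=0$ by $v_k(0)$ and use shift invariance:
\[
\E[N_0v_k(0)]\le\E[\eta_0(0)v_k(0)]+\E[N_0v_{k+1}(0)].
\]
Since $\sum_kv_k(0)=1$, iteration gives $\E[N_0v_k(0)]\le\rho$ for all $k\ge1$ and all $T$. If $0\notin B$, then $v_k(0)>0$ for some $k\ge1$. Hence $\int_0^\infty\phi_0(t)\,dt<\infty$ almost surely. The function $\phi_0$ is Lipschitz, because the marks that affect the origin have total rate $2$. So $\phi_0(t)\to0$, and bounded convergence gives $\limsup j(\bar\eta_t)\le c+\gamma$. Let $\gamma\to0$.
\end{proof}

Apply Lemma~\ref{lem:compare} to $\eta$ and $\xi^\kappa$, with $\kappa$ below $\Phi(\rho)$ for a lower bound, and with $\kappa$ above $\Phi(\rho)$ for an upper bound. If $\rho\ge\rho_c$, use Lemma~\ref{lem:upper} for the upper bound instead. We obtain
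\begin{equation}\label{eq:flux}
\lim_{T\to\infty}\frac1T\int_0^Tj(\eta_t)\,dt=\Phi(\rho)
\end{equation}
for every ergodic $(a,\eta_0)$ of finite density $\rho$.

\begin{Lemma}\label{lem:Q}
There are a sequence $T_n\to\infty$ and a probability measure $Q$ on $[0,c]$ with mean $\Phi(\rho)$ such that, whenever $\bar R(\kappa)<\infty$,
\begin{align}
\lim_{t\to\infty}\E\big(\eta_t\wedge\xi^\kappa_t\big)(0)&=\int\bar R(\lambda\wedge\kappa)\,Q(d\lambda),\label{eq:Q1}\\
\lim_{n\to\infty}\frac1{T_n}\int_0^{T_n}j\big(\eta_t\wedge\xi_t^\kappa\big)\,dt&=\int(\lambda\wedge\kappa)\,Q(d\lambda).\label{eq:Q2}
\end{align}
\end{Lemma}

\begin{proof}
Since $\E\eta_t(0)=\rho$, the time averages of the law of $(a,\eta_t)$ are tight. Choose $T_n$ along which they converge. The limit is shift invariant, and it is invariant for the dynamics with $a$ frozen. By Corollary~\ref{cor:Zd}, the conditional law of $\eta$ given $a$ is a mixture of the $\nu_\lambda^a$, with $\lambda\le\inf_xa_x=c$. The parameter of the mixture is the spatial average $\ell$ of $a_xg(\eta(x))$. This is a shift invariant random variable, so it is independent of the ergodic field $a$. Let $Q$ be its law. By \eqref{eq:flux}, its mean is $\Phi(\rho)$.

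Fix $\kappa$, and let $\bar\P$ be any limit of the time averages of the law of $(a,\eta_t,\xi^\kappa_t)$ along a subsequence of $T_n$. Denote the coordinates by $(a,\eta,\xi)$. The measure $\bar\P$ is shift invariant and invariant for the coupled dynamics. By \eqref{eq:Delta} we have $\bar\E\alpha=0$, so no cancellation occurs in the coupled process started from $\bar\P$.

We claim that $\bar\P$-almost surely $\eta\le\xi$ or $\eta\ge\xi$. Suppose that $\eta(x)>\xi(x)$ and $\eta(y)<\xi(y)$. Since $x-y$ is a difference of two sums of elements of the support of $p$, some site $z$ can be reached from both $x$ and $y$. Let $x'$ be the next site on a path from $x$ to $z$. A run of $\xi(x)+1$ marks from $x$ to $x'$, all with $U\le g_x(1)$, moves one discrepancy to $x'$ and changes $\eta-\xi$ in no other way. Continue in this way to $z$, and then do the same from $y$. A cancellation occurs on the way or at $z$. With positive probability these are the only marks at or into the sites involved during a unit of time. This proves the claim.

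The spatial average of $a_xg(\xi(x))$ is $\kappa$. So $\eta\le\xi$ if $\ell<\kappa$, and $\eta\ge\xi$ if $\ell>\kappa$. Conditioning an ergodic field on a shift invariant event does not change its law. So on either of the events $\{\ell=\kappa,\ \eta\le\xi\}$ and $\{\ell=\kappa,\ \eta\ge\xi\}$ the two ordered configurations have the same law, and they are equal. Thus $\eta\wedge\xi$ is $\eta$ on $\{\ell\le\kappa\}$, and it is $\xi$ on $\{\ell>\kappa\}$, an event independent of $(a,\xi)$. The density and the flux of $\eta\wedge\xi$ under $\bar\P$ are therefore the right sides of \eqref{eq:Q1} and \eqref{eq:Q2}. This proves \eqref{eq:Q2}. It also proves \eqref{eq:Q1}, because $(\eta_t\wedge\xi_t^\kappa)(0)$ is uniformly integrable and its mean is nondecreasing by \eqref{eq:Delta}.
\end{proof}

\begin{Lemma}\label{lem:dirac}
The measure $Q$ is the point mass at $\Phi(\rho)$.
\end{Lemma}

\begin{proof}
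If $\rho\ge\rho_c$, then $Q$ is a measure on $[0,c]$ with mean $c$, and we are done. In general it suffices to show that $Q$ is a point mass.

Fix $\kappa\in(0,c)$. Put $F(\kappa)=\int(\lambda\wedge\kappa)\,Q(d\lambda)$ and $m_t=\E(\eta_t\wedge\xi_t^\kappa)(0)$. Then $m_t\uparrow m_\infty\le\bar R(\kappa)<\rho_c$. Start a process $\zeta$ at time $s$ from $\eta_s\wedge\xi_s^\kappa$, which is jointly ergodic with $a$. For $t\ge s$ it has density $m_s$, and $\zeta_t\le\eta_t\wedge\xi^\kappa_t$. So
\[
0\le j(\eta_t\wedge\xi_t^\kappa)-j(\zeta_t)\le m_\infty-m_s .
\]
By \eqref{eq:flux} for $\zeta$ and by \eqref{eq:Q2}, we get $|F(\kappa)-\Phi(m_s)|\le m_\infty-m_s$. Let $s\to\infty$ and use \eqref{eq:Q1}. The result is
\begin{equation}\label{eq:tartar}
\bar R(F(\kappa))=\int\bar R(\lambda\wedge\kappa)\,Q(d\lambda),\qquad 0<\kappa<c .
\end{equation}

The function $R$ is analytic in a complex neighbourhood of $[0,1)$, so $\bar R$ is real analytic on $[0,c)$. Suppose that the extreme points $\lambda_-\le\lambda_+$ of the support of $Q$ are distinct, and let $\lambda_-<\kappa<\lambda_+$. Take right derivatives in \eqref{eq:tartar} and cancel the positive factor $Q((\kappa,c])$. This gives $\bar R'(F(\kappa))=\bar R'(\kappa)$. Also $\lambda_-<F(\kappa)<\kappa$, so the iterates of $\kappa$ under the continuous map $F$ decrease to $\lambda_-$. Hence $\bar R'=\bar R'(\lambda_-)$ on $(\lambda_-,\lambda_+)$, and $\bar R$ is linear on $[0,c)$ by analyticity. The $k$-th Taylor coefficient of $\bar R$ at $0$ is that of $R$ multiplied by $\E a_0^{-k}>0$. So $R$ is linear too, which contradicts $R(1-)=\infty$.
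\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Take $\kappa=\Phi(\rho)$ and $\xi=\xi^\kappa$. By \eqref{eq:Q1} and Lemma~\ref{lem:dirac},
\[
\Delta(t)=\bar R(\kappa)-\E(\eta_t\wedge\xi_t)(0)\longrightarrow0 .
\]
If $\rho\le\rho_c$, the two processes have the same density, and $\E|\eta_t(0)-\xi_t(0)|=2\Delta(t)\to0$.

If $\rho>\rho_c$, then $\kappa=c$, and Lemma~\ref{lem:upper} gives
\[
\E\big(g_0(\eta_t(0))-g_0(\xi_t(0))\big)^+\le j(\eta_t)-c+\Delta(t)\le o(1).
\]
Apply Lemma~\ref{lem:empty}(a) conditionally on $a$, using $g_0(1)\ge c\,g(1)$. It shows that $\P(\xi_t(0)<\eta_t(0),\ \xi_t(0)\le M)\to0$ for every $M$. The law of $\xi_t(0)$ does not depend on $t$, so $\P(\xi_t(0)<\eta_t(0))\to0$. Also $\P(\xi_t(0)>\eta_t(0))\le\Delta(t)\to0$.

This proves the first assertion. The second follows from it by shift invariance, because $\xi_t$ has conditional law $\nu^a_{\Phi(\rho)}$ given $(a,\eta_0)$.
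\end{proof}

\end{document}
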